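\documentclass[a4paper,12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\G}{\mathbf{G}}

\begin{document}
\title{Lattices that are Irreducible Modulo Every Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
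In 1976 Thompson asked which lattices for finite groups are irreducible modulo every prime. We answer this up to finitely many building blocks: every such lattice is an orthogonal power of a tensor product whose factors are basic spin lattices of Gow or belong to a fixed finite set.
\end{abstract}

\section{Introduction}

Let $\Lambda\neq 0$ be a free $\Z$-module of finite rank and let $G\leq \GL(\Lambda)$ be a finite group. Assume that $\Lambda/p\Lambda$ is a simple $\F_pG$-module for every prime $p$. Thompson \cite{Thompson} observed that $\Lambda$ is then either $\Z$ or an even unimodular lattice, and he asked which lattices arise in this way (see also \cite{GGN}). The classical examples are the root lattice $E_8$, the Leech lattice and the Thompson--Smith lattice of rank $248$.

Gow \cite{Gow} found two infinite series in the basic spin representations of $2.A_n$ and $2.S_n$, where $n$ is an odd square, respectively twice a square. Gross \cite{Gross} placed Thompson's condition in the wider setting of globally irreducible representations, and these have since been studied one family of groups at a time. Tiep treated the basic spin representations \cite{TiepSpin} as well as $L_2(q)$, the Suzuki groups and many sporadic groups \cite{Tiep}. The symmetric groups are dealt with in \cite{KP}, and the alternating groups and all double covers in \cite{FM}. For the groups of Lie type the main result is due to Tiep and Zalesskii \cite{TZ}. It concerns unramified representations that stay irreducible in the defining characteristic $p$, and it requires $p>3$.

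We show that Gow's series are the only infinite ones. More precisely, every lattice satisfying Thompson's condition is an orthogonal sum of copies of a tensor product of \emph{basic} lattices, and all but finitely many basic lattices are those of Gow (Theorem \ref{main}). The remaining finite set is not enumerated here. In particular we do not decide which sporadic groups contribute to it. The proof uses the classification of finite simple groups.

Section \ref{methods} reduces the problem to quasi-simple groups and collects the properties of the obstruction to lifting a representation modulo $p^2$. Using this obstruction, and testing it on root subgroups, are ideas from \cite{TZ}. In Section \ref{large} we carry this out for all $q\geq 4$, including the powers of $2$ and $3$. For $q\leq 3$ root subgroups give no information. Here we restrict instead to a subgroup $\SL_2(q^2)$ of a non-split Levi subgroup (Section \ref{small}). Section \ref{twisted} deals with the Suzuki and Ree groups. The last section combines these results with \cite{FM}.

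\section{Methods}\label{methods}

\subsection{Thompson lattices}

\begin{definition}
A pair $(G,\Lambda)$ as in the introduction is called a \emph{Thompson pair}, and $\Lambda$ is called a \emph{Thompson lattice}. We always assume that $-1\in G$. The pair and the lattice are called \emph{basic} if $G$ has a quasi-simple normal subgroup $S$ that acts absolutely irreducibly on $\Q\Lambda$. We then call $S$ the \emph{component} of the pair.
\end{definition}

\begin{remark}\label{unimod} (\cite{Thompson})
Let $(G,\Lambda)$ be a Thompson pair. A $G$-sublattice that is contained in no $p\Lambda$ maps onto $\Lambda/p\Lambda$ for all $p$, so it equals $\Lambda$. Hence all non-zero $G$-lattices in $\Q\Lambda$ are rational multiples of $\Lambda$, and $\Q\Lambda$ is irreducible. In particular a positive definite $G$-invariant form can be rescaled so that $\Lambda$ is unimodular. The even sublattice is $G$-invariant of index at most $2$. So if the rank is not $1$, then $\Lambda$ is even and its rank is divisible by $8$.
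\end{remark}

For $N\leq G$ we write $\langle N\rangle_\Q$ for the $\Q$-span of $N$ in $\End(\Q\Lambda)$.

\begin{lemma}\label{order}
Let $(G,\Lambda)$ be a Thompson pair and let $N\leq G$ be a subgroup such that any two distinct conjugates of $N$ commute elementwise. Then $\mathcal{O}_N:=\langle N\rangle_\Q\cap\End(\Lambda)$ is a direct product of full matrix rings over $\Z$.
\end{lemma}

\begin{proof}
The algebra $\mathcal{O}_N/p\mathcal{O}_N$ embeds into $\End(\Lambda/p\Lambda)$. The distinct $G$-conjugates of its radical commute, so they generate a nilpotent algebra $R$ that is normalised by $G$. Then $R(\Lambda/p\Lambda)$ is a proper submodule, whence $R=0$. So $\mathcal{O}_N/p\mathcal{O}_N$ is semisimple for all $p$, and $\mathcal{O}_N$ is a separable $\Z$-algebra (see \cite[Chapter II]{DI}). Its center is finite and \'etale over $\Z$, so it is a product of copies of $\Z$ by Minkowski's theorem. The corresponding factors of $\mathcal{O}_N$ are Azumaya algebras over $\Z$. They are matrix rings because the Brauer group of $\Z$ is trivial.
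\end{proof}

Taking $N=G$ we see that $\Q\Lambda$ is absolutely irreducible. So the unimodular form of Remark \ref{unimod} is unique, and we always endow $\Lambda$ with this form.

\subsection{Reduction to quasi-simple groups}

By Lemma \ref{order} the usual reductions of Clifford theory can be performed over $\Z$.

\begin{proposition}\label{reduction}
Every Thompson lattice is isometric to an orthogonal sum of copies of $\Lambda_1\otimes\cdots\otimes\Lambda_t$, where $t\geq 0$ and the $\Lambda_i$ are basic Thompson lattices.
\end{proposition}

\begin{proof}
We use induction on the rank, which we may assume to be greater than $1$.

Assume that $\mathcal{O}_N$ has more than one factor for some normal subgroup $N$. Its central idempotents decompose $\Lambda$ into an orthogonal sum of sublattices that are transitively permuted by $G$. So $\Lambda$ is induced from one summand. The reductions of this summand are simple for its stabiliser, and we are done by induction.

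We may therefore assume that $\mathcal{O}_N$ is a single matrix ring for all normal subgroups $N$. Then abelian normal subgroups lie in $\{\pm1\}$. The group $O_p(G)$ acts trivially on $\Lambda/p\Lambda$. By Minkowski's lemma it is trivial for odd $p$ and elementary abelian for $p=2$. So the Fitting subgroup of $G$ is $\{\pm1\}$. As $G\neq\{\pm1\}$, it has a quasi-simple subnormal subgroup $S_1$. Its conjugates $S_1,\ldots,S_r$ commute and generate a normal subgroup $N$.

The center of $\langle S_i\rangle_\Q$ lies in the center $\Q$ of $\langle N\rangle_\Q$. By Lemma \ref{order} the $\mathcal{O}_{S_i}$ are therefore commuting full matrix rings over $\Z$. This gives
$$\Lambda=\Lambda_1\otimes\cdots\otimes\Lambda_r\otimes\Lambda'\quad\mbox{with}\quad \mathcal{O}_{S_i}=\End(\Lambda_i).$$
Every automorphism of a matrix ring over $\Z$ is inner. So every $g\in G$ is the tensor product of isomorphisms $g_i:\Lambda_i\to\Lambda_{g(i)}$ and some $g'\in\GL(\Lambda')$, all unique up to sign. The elements $\pm g'$ form a finite group $G'$. The normaliser $H_i$ of $S_i$ in $\GL(\Lambda_i)$ is finite, as $S_i$ is absolutely irreducible.

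Let $U_1$ be an $H_1$-submodule of $\Lambda_1/p\Lambda_1$ and let $U'$ be a $G'$-submodule of $\Lambda'/p\Lambda'$. Then $U_{g(1)}:=g_1U_1$ only depends on $g(1)$, and $U_1\otimes\cdots\otimes U_r\otimes U'$ is a $G$-submodule of $\Lambda/p\Lambda$. Hence the $(H_i,\Lambda_i)$ are basic Thompson pairs and $(G',\Lambda')$ is a Thompson pair. By uniqueness of the invariant forms the $g_i$ are isometries, so the tensor product of these forms is the form on $\Lambda$. Now apply induction to $\Lambda'$.
\end{proof}

\begin{remark}\label{clifford}
Let $(G,\Lambda)$ be basic with component $S$, and let $k:=\overline{\F}_p$ for some prime $p$. Then $|Z(S)|\leq 2$. By Clifford's theorem $k\otimes\Lambda$ is a semisimple $kS$-module, and its simple summands are conjugate under $\Aut(S)\times\Gal(k/\F_p)$. They are non-trivial by Minkowski's lemma.
\end{remark}

\subsection{Lifting modulo $p^2$}

From now on $k=\overline{\F}_p$ and $W$ is its ring of Witt vectors. The Teichm\"uller representative of $t\in k$ is denoted by $[t]$.

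\begin{definition}
Let $H$ be a finite group. A finite dimensional $kH$-module $M$ \emph{lifts} if $M\cong\tilde M/p\tilde M$ for some $(W/p^2W)H$-module $\tilde M$ that is free over $W/p^2W$.
\end{definition}

This property passes to subgroups of $H$, and it is invariant under $\Aut(H)$.

\begin{lemma}\label{lift}
Let $M$ and $N$ be $kH$-modules.
\begin{itemize}
\item[a)] If $M\oplus N$ lifts, then $M$ lifts.
\item[b)] If $M\otimes N$ lifts and $p\nmid\dim(N)$, then $M$ lifts.
\end{itemize}
\end{lemma}

\begin{proof}
Lift the matrices of the elements $g\in H$ on $M$ arbitrarily to matrices $\tilde g$ over $W/p^2W$, and write $\tilde g\tilde h=(1+p\,c_M(g,h))\widetilde{gh}$. Then $c_M$ is a $2$-cocycle with values in $\End(M)$, and $M$ lifts if and only if $c_M$ is a coboundary.

For a) we choose block diagonal matrices and apply the equivariant projection $\End(M\oplus N)\to\End(M)$.

For b) we may take $c_{M\otimes N}=c_M\otimes1+1\otimes c_N$. The partial trace over $N$ is equivariant, so $\dim(N)c_M+\tr(c_N)\mathrm{id}_M$ is a coboundary. Now $\tr(c_N)$ is the cocycle of the character $\det(N)$, which lifts to $[\det(N)]$. Hence $c_M$ is a coboundary.
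\end{proof}

Together with Remark \ref{clifford} this yields the following condition.

\begin{corollary}\label{summands}
Let $(G,\Lambda)$ be basic with component $S$. Then every simple summand of the $kS$-module $k\otimes\Lambda$ lifts.
\end{corollary}

\subsection{The group $\SL_2(q)$}

Let $L(m)$ be the simple $\SL_2(k)$-module of highest weight $m$. Lifts of these modules are also studied in \cite{TZ}. We give a short argument that works for all primes.

\begin{lemma}\label{SL2}
Let $q=p^f>2$ and $0\leq m\leq q-1$. Assume that the $k\SL_2(q)$-module $L(m)$ lifts. Then $m\in\{0,q-1\}$, or $f=1$ and $m=p-2$.
\end{lemma}

\begin{proof}
Let $U=\{x(t)\mid t\in\F_q\}$ be the group of upper unitriangular matrices. For $j\in\Z/f\Z$ put
$$y_j:=-\sum_{t\in\F_q^\times}[t]^{-p^j}x(t)\in WU .$$
Let $\zeta$ be a primitive $p$th root of unity, let $\Tr:\F_q\to\F_p$ be the trace, and put $\gamma:=-\sum_{t\neq0}[t]^{-1}\zeta^{\Tr(t)}$. As $\sum_{t\ne0}t^{-1}\Tr(t)=-1$ we have $\gamma\equiv\zeta-1\pmod{(\zeta-1)^2}$. The automorphism $\zeta\mapsto\zeta^b$ multiplies $\gamma$ by $[b]$. Hence $\gamma^{p-1}=pu$ for some $u\in W^\times$. For $a\in\F_q$ the character $x(t)\mapsto\zeta^{\Tr(at)}$ takes the value $[a]^{p^j}\gamma$ on $y_j$. Therefore
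\begin{equation}\label{rel}
y_j^p=pu\,y_{j+1}.
\end{equation}

Write $m=\sum_{j=0}^{f-1} m_jp^j$ with $0\leq m_j<p$. Then $L(m)=\bigotimes_j L(m_j)^{(p^j)}$, and $x(t)$ acts as $\prod_j\exp(t^{p^j}e_j)$. Here $e_j$ acts on the $j$th factor as a nilpotent Jordan block of size $m_j+1$. Summing over $t$ shows that $y_j$ acts on $L(m)$ as $e_j$.

On a lift of $L(m)$ we hence have $y_j^{m_j+1}=ph_j$ for some endomorphism $h_j$. Now \eqref{rel} gives $u\,e_{j+1}=e_j^{\,p-1-m_j}h_j$ on $L(m)$, so
$$e_{j+1}L(m)\subseteq e_j^{\,p-1-m_j}L(m).$$
If $f=1$ and $m\leq p-3$, this forces $e_0=0$ and hence $m=0$. Let $f\geq2$ and $m_j<p-1$ for some $j$. Then $e_{j+1}$ is zero on $L(m)/e_jL(m)$, so $m_{j+1}=0$. Repeating the argument with $j+1,j+2,\ldots$ we obtain $m=0$.
\end{proof}

\section{Groups of Lie type, general results}\label{general}

\subsection{Notation and statement}

Let $\G$ be a simple simply connected algebraic group of rank $r$ over $k$, with set of simple roots $\Delta$. Let $F$ be a Frobenius endomorphism with $F(x_\alpha(t))=x_{\tau\alpha}(t^q)$ for $\alpha\in\Delta$. Here $q$ is a power of $p$ and $\tau$ is a symmetry of the Dynkin diagram preserving root lengths. The Suzuki and Ree groups are postponed to Section \ref{twisted}.

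For a weight $\lambda$ put $\lambda_\alpha:=\langle\lambda,\alpha^\vee\rangle$. By \cite{Steinberg63} the simple $k\G^F$-modules are the restrictions of the simple $\G$-modules $L(\lambda)$ with $0\leq\lambda_\alpha\leq q-1$ for all $\alpha\in\Delta$. The Steinberg module is $L((q-1)\rho)$, where $\rho$ is the sum of the fundamental weights. We refer to \cite{Jantzen} for standard facts about $\G$-modules.

Sections \ref{large} and \ref{small} prove the following theorem. For $p>3$ it is essentially contained in \cite{TZ}.

\begin{theorem}\label{Lie}
Assume that $q\geq4$ or $r\geq5$, and that $\G^F$ is not $G_2(4)$ or $G_2(5)$. If the simple $k\G^F$-module $L(\lambda)$ lifts, then it is the trivial module, the Steinberg module, or the module $L(p-2)$ of $\SL_2(p)$.
\end{theorem}

\subsection{Restrictions to Levi subgroups}

For $J\subseteq\Delta$ let $\G_J$ be the subgroup generated by the root subgroups for $\pm J$. It is simply connected, so $\G_\alpha\cong\SL_2(k)$ for $\alpha\in\Delta$.

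\begin{remark}\label{smith}
The sum of the weight spaces of $L(\lambda)$ over a coset of $\Z J$ is a direct summand of $L(\lambda)$ as a $\G_J$-module. For the coset $\lambda+\Z J$ we call it the \emph{top summand}. By \cite{Smith} this is the simple $\G_J$-module with highest weight $(\lambda_\alpha)_{\alpha\in J}$.
\end{remark}

\begin{lemma}\label{level}
Let $\alpha,\beta\in\Delta$ be adjacent and put $c:=-\langle\beta,\alpha^\vee\rangle\in\{1,2,3\}$. Let $M$ be the $\G_\alpha$-summand of $L(\lambda)$ for the coset $\lambda-\beta+\Z\alpha$.
\begin{itemize}
\item[a)] If $\lambda_\alpha=0$ and $p\nmid\lambda_\beta$, then $M\cong L(c)$.
\item[b)] Let $p\geq5$, and $p\geq7$ in type $G_2$. If $\lambda_\alpha=p-2$ and $\lambda_\beta\in\{p-2,p-1\}$, then $L(p-2-c)$ is a direct summand of $M$.
\end{itemize}
\end{lemma}

\begin{proof}
By Remark \ref{smith} we may assume that $\Delta=\{\alpha,\beta\}$. Let $\mathfrak u$ be the span of the negative root vectors $f_{\beta+i\alpha}$, $0\leq i\leq c$, in the Lie algebra $\mathfrak g$ of $\G$. As a $\G_\alpha$-module it is generated by the highest weight vector $f_\beta$ of weight $c$. By the Poincar\'e--Birkhoff--Witt theorem, applying $\mathfrak u$ to the top summand gives a $\G_\alpha$-epimorphism
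$$\mathfrak u\otimes L(\lambda_\alpha)\to M .$$

{\bf a)} Let $v$ be a highest weight vector of $L(\lambda)$. Then $f_\beta v\neq0$, because $e_\beta f_\beta v=\lambda_\beta v$. So $M$ is a non-zero highest weight module of highest weight $c$. The contravariant form of $L(\lambda)$ is non-degenerate on $M$, hence $M$ is simple.

{\bf b)} The character of $\mathfrak u\otimes L(p-2)$ is the sum of the Weyl characters of highest weights $p-2-c+2i$, $0\leq i\leq c$. For $1\leq i\leq c$ we have $-1-c+2i\not\equiv\pm(1+c)\pmod p$. By the linkage principle $L(p-2-c)$ is therefore a block component of $\mathfrak u\otimes L(p-2)$. It remains to show that its highest weight vector $z$ has non-zero image in $M$.

Consider $z$ as an element of the generalised Verma module for $\mathfrak g$ that is induced from the top summand. It is annihilated by $e_\alpha$ and has weight $\lambda-\delta$, where $\delta=\beta+c\alpha=s_\alpha(\beta)$ is a root. Assume that $z$ maps to $0$ in $L(\lambda)$. Then $e_\beta z=0$, since this vector lies in the top summand. The eigenvalues of the Casimir element for the highest weights $\lambda$ and $\lambda-\delta$ then agree, which means that
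$$\langle\lambda+\rho,\delta^\vee\rangle\equiv1\pmod p .$$
We have $\delta^\vee=\beta^\vee+c'\alpha^\vee$ with $c':=-\langle\alpha,\beta^\vee\rangle$. So the left hand side is congruent to $-c'$ or $-1-c'$, and $p$ divides $c'+1$ or $c'+2$. This contradicts the assumption on $p$.
\end{proof}

\subsection{The subgroups $\SL_2(q)$ and $\SL_2(q^2)$}

\begin{definition}
Two orthogonal roots $\alpha,\beta\in\Delta$ are called \emph{exchangeable} if there is an element $w$ of the Weyl group with $w\tau\alpha=\beta$ and $w\tau\beta=\alpha$.
\end{definition}

\begin{lemma}\label{subgroups}
Assume that the $k\G^F$-module $L(\lambda)$ lifts. Then so does the restriction of the $\G$-module $L(\lambda)$ to each of the following groups:
\begin{itemize}
\item[a)] $\SL_2(q)\leq\G_\alpha$, for $\alpha\in\Delta$;
\item[b)] $H_{\alpha,\beta}:=\{(g,g^{(q)})\mid g\in\SL_2(q^2)\}\leq\G_\alpha\times\G_\beta$, for exchangeable $\alpha,\beta$.
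\end{itemize}
\end{lemma}

\begin{proof}
For b) let $\dot w$ be a representative of $w$ and put $F'(g):=\dot wF(g)\dot w^{-1}$. The roots $\alpha$ and $\beta$ are linearly independent. After multiplying $\dot w$ by an element of the maximal torus we may therefore assume that $F'(x_\alpha(t))=x_\beta(t^q)$ and $F'(x_\beta(t))=x_\alpha(t^q)$. Then $H_{\alpha,\beta}\leq\G^{F'}$. By Lang's theorem $\G^{F'}$ is conjugate to $\G^F$ in $\G$. Since $L(\lambda)$ is a $\G$-module, its restriction to $\G^{F'}$ lifts as well.

For a) we argue in the same way with an element $w$ such that $w\tau\alpha=\alpha$. It exists because $\alpha$ and $\tau\alpha$ have the same length.
\end{proof}

\section{The groups of Lie type for $q\geq4$}\label{large}

\begin{proof}[Proof of Theorem \ref{Lie} for $q\geq4$]
By Lemmas \ref{subgroups} a) and \ref{lift} a), every $\G_\alpha$-summand of $L(\lambda)$ lifts as a module for $\SL_2(q)$. Applying Lemma \ref{SL2} to the top summands we obtain, for every $\alpha\in\Delta$,
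$$\lambda_\alpha\in\{0,q-1\},\quad\mbox{or}\quad q=p\mbox{ and }\lambda_\alpha=p-2 .$$
This proves the theorem for $r=1$, so let $r\geq2$ and $\lambda\neq0$. Note that the non-zero $\lambda_\alpha$ are prime to $p$.

Assume that some coefficient of $\lambda$ vanishes. Then there are adjacent $\alpha,\beta$ with $\lambda_\alpha=0\neq\lambda_\beta$. By Lemma \ref{level} a) the module $L(c)$ lifts, where $1\leq c\leq3$. By Lemma \ref{SL2} this is only possible for $c=3$ and $q\in\{4,5\}$. These are the excluded groups $G_2(4)$ and $G_2(5)$.

Assume now that $q=p$ and $\lambda_\alpha=p-2$ for some $\alpha$. Choose $\beta$ adjacent to $\alpha$. Then $L(p-2-c)$ lifts by Lemma \ref{level} b). As $1\leq p-2-c\leq p-3$, this contradicts Lemma \ref{SL2}. Hence $\lambda=(q-1)\rho$.
\end{proof}

\section{The groups of Lie type for $q\leq3$}\label{small}

In this section $q=p\in\{2,3\}$ and $r\geq5$, and we assume that $L(\lambda)$ lifts.

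\begin{lemma}\label{pairs}
If $\alpha$ and $\beta$ are exchangeable, then $\lambda_\alpha=\lambda_\beta\in\{0,q-1\}$.
\end{lemma}

\begin{proof}
The top summand for $\{\alpha,\beta\}$ restricts to $H_{\alpha,\beta}\cong\SL_2(q^2)$ as
$$L(\lambda_\alpha)\otimes L(\lambda_\beta)^{(q)}=L(\lambda_\alpha+q\lambda_\beta).$$
This module lifts by Lemmas \ref{subgroups} b) and \ref{lift} a). Since $q^2$ is not a prime, Lemma \ref{SL2} gives $\lambda_\alpha+q\lambda_\beta\in\{0,q^2-1\}$.
\end{proof}

\begin{remark}\label{orbits}
In the types $A_r$, $E_6$, $E_7$ and $E_8$ the roots orthogonal to a given root form an irreducible system, of type $A_{r-2}$, $A_5$, $D_6$ and $E_7$ respectively. So the Weyl group is transitive on ordered pairs of orthogonal roots, and any two non-adjacent simple roots are exchangeable.

In the types $B_r$, $C_r$ and $D_r$ we use the standard numbering, with $\alpha_i=\varepsilon_i-\varepsilon_{i+1}$ for $i<r$. As $r\geq5$, the ordered pairs of roots $\pm\varepsilon_i\pm\varepsilon_j$ with disjoint supports form one orbit under the Weyl group, and this orbit is $\tau$-stable. So $\alpha_i$ and $\alpha_j$ are exchangeable if $i,j<r$ and $|i-j|\geq2$. In type $D_r$ also $\alpha_1$ and $\alpha_r$ are exchangeable.
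\end{remark}

\begin{proof}[Proof of Theorem \ref{Lie} for $q\leq3$]
The complement of a path with at least four vertices is a connected graph, and so are the complements of the diagrams $E_6$, $E_7$, $E_8$. In the types $A$, $D$ and $E$, Lemma \ref{pairs} and Remark \ref{orbits} therefore give $\lambda\in\{0,(q-1)\rho\}$.

In the types $B_r$ and $C_r$ they give $\lambda=(a,\ldots,a,b)$ with $a\in\{0,q-1\}$. We assume that $b\neq a$ and derive a contradiction. Put $J:=\{\alpha_{r-1},\alpha_r\}$, so that $\G_J\cong\Sp_4(k)$, and let $N$ be the top summand for $J$. Then $N$ is neither trivial nor the Steinberg module of $\Sp_4(q)$.

{\bf The case $q=2$.} Up to an automorphism of $\Sp_4(2)\leq\G^F$, the module $N$ is the natural module of dimension $4$. Its restriction to $\SL_2(4)\leq\Sp_4(2)$ is $L(1)\oplus L(2)$. This does not lift by Lemmas \ref{lift} a) and \ref{SL2}.

{\bf The case $q=3$.} Put $H:=H_{\alpha_1,\alpha_{r-1}}\cong\SL_2(9)$. The top summand for $\{\alpha_1\}\cup J$ is the outer tensor product $L(a)\boxtimes N$, and its restriction to $H$ lifts.

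Let $a=2$. The simple $k\Sp_4(3)$-modules other than the Steinberg module have the dimensions $1,4,5,10,14,16,25,40$ (see \cite{Luebeck}). So $\dim(N)$ is prime to $3$. By Lemma \ref{lift} b) the $k\SL_2(9)$-module $L(2)$ lifts, contradicting Lemma \ref{SL2}.

Let $a=0$. Then $\G_{\alpha_1}$ acts trivially on $L(a)\boxtimes N$. By Lemma \ref{level} a) the $\G_{\alpha_{r-1}}$-module $N$ has a summand $L(c)$ with $c\in\{1,2\}$. Its restriction to $H$ is $L(3c)$, which again does not lift.
\end{proof}

\section{The Suzuki and Ree groups}\label{twisted}

We first exclude the Steinberg module. This applies to all groups of Lie type.

\begin{lemma}\label{steinberg}
Let $(G,\Lambda)$ be basic, and assume that its component $S$ is a quotient of $\G^F$ for some Steinberg endomorphism $F$. Then the Steinberg module is not a summand of $k\otimes\Lambda$.
\end{lemma}

\begin{proof}
The Steinberg module lies in a block of defect zero. If it is a summand, then $\Lambda$ affords the Steinberg character. Let $U$ be a Sylow $p$-subgroup of $S$, let $B:=N_S(U)$, and let $\ell$ be a prime divisor of $[S:B]$. As $\ell\neq p$, the $U$-fixed space of $\overline{\F}_\ell\otimes\Lambda$ has dimension $1$. By Remark \ref{clifford} the $U$-fixed spaces of all its simple summands have the same dimension. So $\overline{\F}_\ell\otimes\Lambda$ is simple. But the Steinberg representation is reducible modulo every prime divisor of $[S:B]$ by \cite{Steinberg57}.
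\end{proof}

\begin{proposition}\label{SuzRee}
For $q>3$ none of the groups ${}^2B_2(q)$, ${}^2G_2(q)$, ${}^2F_4(q)$ is the component of a basic Thompson pair.
\end{proposition}

\begin{proof}
Assume that $S$ is such a component and let $\chi$ be its character on $\Lambda$. Then $\chi$ is irreducible and rational. It has even degree by Remark \ref{unimod}, and it is not the Steinberg character by Lemma \ref{steinberg}. Let $M$ be a simple summand of $k\otimes\Lambda$. It is non-trivial, and it lifts by Corollary \ref{summands}. We use the description of the simple modules in \cite{Steinberg63}.

{\bf The groups ${}^2B_2(q)$.} By \cite{Suzuki} the only real irreducible character of even degree is the Steinberg character.

{\bf The groups ${}^2G_2(q)$.} By \cite{Ward} every real irreducible character of even degree has degree prime to $3$. As $\dim(M)$ divides $\chi(1)$, it is prime to $3$ too. The simple modules are tensor products of Frobenius twists of modules of dimension $7$ and $27$, so all tensor factors of $M$ have dimension $7$. By Lemma \ref{lift} b) a $7$-dimensional simple module lifts. The centraliser of an involution is $2\times L_2(q)$, and the fixed space of the involution on this module is a Frobenius twist of $L(2)$. This contradicts Lemmas \ref{lift} a) and \ref{SL2}.

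{\bf The groups ${}^2F_4(q)$.} Number the simple roots along the diagram so that $\alpha_3$ and $\alpha_4$ are short. Then $M=L(\lambda)$ with $\lambda=(0,0,a,b)$ and $0\leq a,b\leq q-1$. Let $N$ be the top summand for $\{\alpha_1,\alpha_3,\alpha_4\}$, on which $\G_{\alpha_1}$ acts trivially. The endomorphism $F$ interchanges $\G_{\alpha_1}$ and $\G_{\alpha_4}$, and $(\G_{\alpha_1}\times\G_{\alpha_4})^F$ projects isomorphically onto $\SL_2(q)\leq\G_{\alpha_4}$. So the restriction of $N$ to this group $\SL_2(q)$ lifts. Conjugating in $\G_{\{\alpha_3,\alpha_4\}}\cong\SL_3(k)$ gives the same for $\SL_2(q)\leq\G_{\alpha_3}$. Now Lemma \ref{SL2} shows that $a,b\in\{0,q-1\}$. If $a\neq b$, then $L(1)$ lifts by Lemma \ref{level} a), which is impossible. So $M$ is trivial or the Steinberg module, a contradiction.
\end{proof}

\section{The classification}

\subsection{Components of Lie type}

Let $\mathcal E$ be the finite set that consists of the simple groups of Lie type with $q\leq3$ and $r\leq4$, including the Tits group, together with
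$$L_2(5),\ L_3(4),\ {}^2B_2(8),\ G_2(4),\ G_2(5),\ U_6(2),\ {}^2E_6(2).$$

\begin{theorem}\label{LieComp}
Let $S$ be the component of a basic Thompson pair. If $S/Z(S)$ is of Lie type, then $S/Z(S)\in\mathcal E$.
\end{theorem}

\begin{proof}
Assume that $S/Z(S)\notin\mathcal E$. All simple groups of Lie type whose exceptional Schur multiplier has even order lie in $\mathcal E$ (see \cite{ATLAS}). Since $|Z(S)|\leq2$, the group $S$ is a quotient of $\G^F$. By Proposition \ref{SuzRee} it is not a Suzuki or Ree group.

The simple summands of $k\otimes\Lambda$ lift, and they are neither trivial nor the Steinberg module. By Theorem \ref{Lie} we have $\G^F=\SL_2(p)$ with $p\geq7$, and all summands are isomorphic to $L(p-2)$. So the Brauer character of $L(p-2)$ is rational. Its value on an element of order $p+1$ is $-(\xi+\xi^{-1})$, where $\xi$ is a primitive $(p+1)$th root of unity. This number is irrational for $p\geq7$.
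\end{proof}

\subsection{Alternating components}

We use the following result of Fayers and Morotti, who call the reductions in question \emph{almost homogeneous}.

\begin{theorem}\label{FM} \cite{FM}
There is an integer $n_0\geq8$ such that the following holds for all $n\geq n_0$. Let $\chi$ be an irreducible character of $A_n$ or $2.A_n$. Assume that, for every prime $p$, all $p$-modular constituents of $\chi$ are conjugate under $S_n$. Then $\chi$ is trivial or a basic spin character.
\end{theorem}

The next proposition determines the possible values of $n$; compare \cite{Gow} and \cite{TiepSpin}. The character values that we use are due to Schur, see \cite{HH}.

\begin{proposition}\label{alt}
Let $(G,\Lambda)$ be basic with component $S$, where $S/Z(S)\cong A_n$ and $n\geq n_0$. Then $S=2.A_n$ acts by a basic spin representation, and $n$ is an odd square or twice a square. The lattice $\Lambda$ is determined by $n$ up to isometry.
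\end{proposition}

\begin{proof}
The characters of $2.S_n$ are rational on $2.A_n$. The sum over an $S_n$-orbit of irreducible Brauer characters of $2.A_n$ is a rational linear combination of their restrictions, so it is rational too. Hence Galois conjugate irreducible Brauer characters of $S$ are conjugate under $\Aut(S)=S_n$. By Remark \ref{clifford} and Theorem \ref{FM} the character $\chi$ of $S$ on $\Lambda$ is a basic spin character. In particular $-1\in S$ and $[G:S]\leq2$.

Let $n$ be odd. Then the character field of $\chi$ contains $\sqrt{(-1)^{(n-1)/2}n}$, so $n$ is a square. The two basic spin characters are interchanged by $S_n$. Hence $G=S$, and $\Lambda$ is unique by Remark \ref{unimod}.

Let $n$ be even. Then the complex representation extends to $2.S_n$, and the matrix $t$ of a preimage of an $n$-cycle satisfies $|\tr(t)|^2=n/2$. Conjugation by $t$ is an automorphism of $\langle S\rangle_\Q=\End(\Q\Lambda)$. So $t=cT$ with $c\in\mathbb C^\times$ and $T\in\GL(\Q\Lambda)$. If $G\neq S$, we can choose $T\in G$. If $G=S$, then $T\Lambda$ is a $G$-lattice, and by Remark \ref{unimod} we can rescale $T$ so that $T\Lambda=\Lambda$. In both cases $T\in\GL(\Lambda)$. Comparing determinants gives $|c|=1$, and hence
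$$n=2\tr(T)^2 .$$
Moreover $T$ is determined by $t$ up to sign and $G\leq\langle S,T\rangle$. So $\Lambda$ is, up to scaling, the unique lattice for $\langle S,T\rangle$.
\end{proof}

For these values of $n$ the lattices exist by \cite{Gow}. We denote them by $\Gamma_n$.

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $\Lambda$ be a lattice for a finite group $G$ such that $\Lambda/p\Lambda$ is a simple $\F_pG$-module for all primes $p$. Then $\Lambda$ is isometric to an orthogonal sum of copies of a tensor product $\Lambda_1\otimes\cdots\otimes\Lambda_t$ of basic Thompson lattices. With finitely many exceptions, the basic Thompson lattices are those in the following table.
\begin{center}
\begin{tabular}{llll}
\toprule
lattice & $n$ & group & rank\\
\midrule
$\Gamma_n$ & $m^2$, $m\geq3$ odd & $2.A_n$ & $2^{(n-3)/2}$\\
$\Gamma_n$ & $2m^2$, $m\geq2$ & $2.S_n$ & $2^{(n-2)/2}$\\
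\bottomrule
\end{tabular}
\end{center}
If $S$ is the component of an exception, then $S/Z(S)$ is sporadic, or alternating of degree less than $n_0$, or belongs to $\mathcal E$.
\end{theorem}

\begin{proof}
The first statement is Proposition \ref{reduction}. Let $\Lambda$ be a basic lattice that is not in the table, with component $S$. By the classification of finite simple groups, Theorem \ref{LieComp} and Proposition \ref{alt}, the group $S/Z(S)$ is one of the finitely many groups listed. The rank of $\Lambda$ is a character degree of $S$, so it is bounded. There are only finitely many positive definite unimodular lattices of bounded rank.
\end{proof}

As the ranks in the table are powers of $2$, we obtain the following restriction.

\begin{corollary}
Only finitely many primes occur as divisors of the ranks of orthogonally indecomposable Thompson lattices.
\end{corollary}

\end{document}
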